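\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{mainprop}[maintheo]{{\sc Proposition}}
\newtheorem{maincor}[maintheo]{{\sc Corollary}}
\newtheorem{lem}{{\sc Lemma}}[section]
\newtheorem{prop}[lem]{{\sc Proposition}}
\newtheorem{defin}[lem]{{\sc Definition}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\hcal}{\mathcal H}
\newcommand{\kcal}{\mathcal K}
\newcommand{\wcal}{\mathcal W}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Zeros of every eigensection]{The zeros of every eigensection of a quantized Anosov map equidistribute at the optimal logarithmic scale}
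\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the zeros of \emph{every} eigensection of a quantized real-analytic Anosov map of the two-torus become equidistributed in all balls of radius $(\log N)^{-\gamma}$, for any $\gamma<\frac12$. No subsequence is discarded, although the masses need not equidistribute, and the statement fails for $\gamma=\frac12$. On a torus of dimension $2m$ the same holds for $\gamma<\frac1{2m}$, provided the fastest expanding and contracting directions are one-dimensional and their leaves are well distributed. For $C^\infty$ maps we obtain a power of $\log\log N$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the distribution of the zeros of individual eigensections of a chaotic quantum map. Let $M=\R^{2m}/\Z^{2m}$ carry its flat K\"ahler form $\omega$, and let $(L,h)\to M$ be the theta line bundle, so that $c_1(h)=\omega$. A quantizable symplectic diffeomorphism $\chi$ of $M$ gives rise to unitary Toeplitz Fourier integral operators
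\[
U_N\colon H^0(M,L^N)\to H^0(M,L^N),
\]
whose construction \cite{Z} is recalled in Section \ref{sec:quant}. We denote by $[Z_s]$ the current of integration over the zero divisor of a section $s$.

If $\chi$ is ergodic, then $\frac1N[Z_s]\to\omega$ along a density one subsequence of any eigenbasis \cite{NV,ShZ}. Assuming decay of correlations, Chang and Zelditch \cite{CZ} showed that this persists in balls of radius $(\log N)^{-\gamma}$ for $\gamma<\frac1{6m}$, again along a density one subsequence. Two questions remain: are there exceptional eigensections, and how small may the balls be? These proofs pass through equidistribution of mass, which is false for some eigensections of cat maps \cite{FNDB}. We answer both questions for Anosov maps of the two-torus by a different route, and extend the result to a class of maps in every dimension.

\subsection{Statement of main results}

We make two dynamical assumptions. By Proposition \ref{prop:examples}, both hold for every smooth area-preserving Anosov map when $m=1$.

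\begin{itemize}
\item[(D)] \emph{Domination.} There are continuous $D\chi$-invariant line fields $E^+,E^-$ with $\omega(E^+,E^-)\ne0$, and a constant $\lambda>0$, with the following property. Let $E^0$ be the $\omega$-orthogonal complement of $E^+\oplus E^-$, and put $J_t^\pm(y)=\|D\chi^{\pm t}|_{E_y^\pm}\|$. Then for $t\ge0$,
\[
J^\pm_t(y)\ge ce^{\lambda t},\qquad \|D\chi^{\pm t}|_{E^0_y}\|\le Ce^{-\lambda t}J_t^\pm(y).
\]
\end{itemize}

The fields $E^\pm$ are then tangent to the strong unstable and strong stable foliations $\wcal^\pm$. For $0<\eps<\frac1{10}$, we call $(t_\eps,\mm_\eps)$ \emph{hitting parameters at scale $\eps$} if, for both signs, every $p\in M$ and every segment $W$ of length one in a leaf of $\wcal^\pm$,
\begin{equation}\label{hit}
\operatorname{length}\{y\in W:\chi^{\pm t_\eps}y\in B(p,\eps/4)\}\ge\mm_\eps>0.
\end{equation}

\begin{itemize}
\item[(H)] \emph{Hitting.} For all small $\eps$ there are hitting parameters with $t_\eps\le C\log\frac1\eps$ and $\mm_\eps\ge c\,\eps^{2m}$.
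\end{itemize}

We speak of the \emph{analytic case} or the \emph{smooth case} according as $\chi$ and the amplitude of its quantization are real-analytic or $C^\infty$. With $C_0$ a large constant, set
\begin{equation}\label{scale}
\eps_N=C_0\Big(\frac{(\log\log N)^2}{\log N}\Big)^{\frac1{2m}}\quad\text{or}\quad
\eps_N=C_0\Big(\frac{(\log\log\log N)^2}{\log\log N}\Big)^{\frac1{2m}}
\end{equation}
in the analytic and the smooth case, respectively.

\subsubsection{Equidistribution of zeros}
Let $D_{p,r}(z)=p+rz$ be the dilation from $B(0,1)$ onto $B(p,r)$.

\begin{maintheo}\label{thm:zeros}
Assume \textup{(D)} and \textup{(H)}. There are constants $C_0,C$ such that, for all large $N$, every eigensection $s$ of $U_N$ satisfies
\[
\bigg|\int_{B(0,1)}\eta\wedge\Big(\frac1{Nr^2}D_{p,r}^*[Z_s]-\omega\Big)\bigg|\le C\|\eta\|_{C^2}\Big(\frac{\eps_N}r\Big)^2
\]
for all $p\in M$, all $\eps_N\le r\le\frac12$ and all test forms $\eta\in\mathcal D^{m-1,m-1}(B(0,1))$. Moreover, $s$ vanishes to order at most $CN\eps_N^2$ at every point.
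\end{maintheo}

In the analytic case, then, the zeros of all eigensections equidistribute at the scale $(\log N)^{-\gamma}$ for every $\gamma<\frac1{2m}$. For $m=1$ this range cannot be enlarged.

\begin{maintheo}\label{thm:sharp}
Let $m=1$, let $A\in\operatorname{SL}(2,\Z)$ be hyperbolic and quantizable for all $N$, and let $U_N$ be its metaplectic quantization. Fix $p\in M$. For infinitely many $N$ there is an eigensection vanishing at $p$ to order at least $cN/\log N$. Along this sequence, $\frac1{Nr^2}D^*_{p,r}[Z_s]$ does not tend to $\omega$ if $r=O((\log N)^{-1/2})$.
\end{maintheo}

\subsubsection{Lower bounds for masses}
Zeros are governed by $\frac1N\log\|s\|_{h^N}^2$, so a very weak lower bound on local masses suffices for Theorem \ref{thm:zeros}. We deduce one from an estimate that holds for arbitrary sections.

\begin{maintheo}\label{thm:mass}
Assume \textup{(D)} and \textup{(H)}, and let $a>0$. There are constants $C_0,C$ such that for all large $N$, all $p\in M$ and all $s\in H^0(M,L^N)$ with $\|s\|_{L^2}=1$,
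\[
\max_{|t|\le C\log N}\int_{B(p,\eps_N)}\|U_N^ts\|_{h^N}^2\,dV\ \ge\
\begin{cases}e^{-N^a}&\text{in the analytic case},\\ N^{-C}&\text{in the smooth case}.\end{cases}
\]
\end{maintheo}

For an eigensection the integral does not depend on $t$. In the analytic case the exponent $\frac1{2m}$ in Theorem \ref{thm:mass} is optimal for every map and in every dimension:

\begin{mainprop}\label{prop:sharp}
Given $C$, there is $c>0$ with the following property. For all large $N$, all $p$ and any unitary $U_N$, some $s$ with $\|s\|_{L^2}=1$ satisfies $\|U_N^ts\|_{h^N}\le\exp(-cN(\log N)^{-1/m})$ on $B(p,c(\log N)^{-1/(2m)})$ for all $|t|\le C\log N$.
\end{mainprop}

\subsubsection{The general estimate}
Theorem \ref{thm:mass} is a special case of the following result, which does not use (H).

\begin{maintheo}\label{thm:general}
Assume \textup{(D)}. There are constants $a_1,C_1,C_2,C_3>0$ such that the following holds for all large $N$. Let $C_2\log N\le\tau\le N^{a_1}$ in the analytic case, and $\tau=C_2\log N$ in the smooth case. Let $(t_\eps,\mm_\eps)$ be hitting parameters at scale $\eps$, put $\Theta=t_\eps+\log\frac1\eps$, and suppose that
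\begin{equation}\label{cond}
\mm_\eps\log\tau\ge C_3\,\Theta\,(\Theta+\log\log\tau).
\end{equation}
Then for all $p\in M$ and $s\in H^0(M,L^N)$,
\[
\max_{|t|\le C_1\log N}\ \sup_{B(p,\eps)}\|U_N^ts\|_{h^N}\ge e^{-\tau}\|s\|_{L^2}.
\]
\end{maintheo}

\begin{maincor}\label{cor:dense}
Let $\chi$ be smooth and satisfy \textup{(D)}, and suppose that every leaf of $\wcal^+$ and of $\wcal^-$ is dense. Then $\frac1N[Z_s]\to\omega$ along every sequence of eigensections with $N\to\infty$.
\end{maincor}

\subsection{Earlier results and the method}
For two-dimensional cat maps, Han \cite{Ha} proved equidistribution of mass along a density one subsequence for $\gamma<\frac14$, and pointed out that short periods obstruct smaller than logarithmic scales. Theorem \ref{thm:sharp} uses the same short periods \cite{BDB}.

The closest results on all eigensections concern semiclassical measures. Following the work of Dyatlov--Jin \cite{DJ} on hyperbolic surfaces (see \cite{DJN} for variable curvature), full support of these measures was proved for \emph{linear} maps by Schwartz \cite{Sch} when $m=1$, and by Dyatlov--J\'ez\'equel \cite{DJe} and Kim \cite{Ki} under irreducibility assumptions when $m\ge2$. Together with the potential theory of \cite{NV,ShZ}, these results give $\frac1N[Z_s]\to\omega$ for those linear maps, on sets of fixed size. They rest on the fractal uncertainty principle, which originates in \cite{BD}. Its explicit exponent \cite{JZ} decays like an iterated exponential as the holes shrink, far too fast to reach a power of $\log N$.

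From \cite{DJ} we take the plan of propagating a hole forwards and backwards in time and then applying an uncertainty principle. From \cite{DJe} we take the idea of using only the fastest directions. Our uncertainty principle, Lemma \ref{lem:band}, is of a different kind. It is related to the Tur\'an--Nazarov inequality \cite{Na} and to Kovrijkine's theorem for several bands \cite{Ko}, and it follows from a classical identity for zeros of orthogonal polynomials. It loses an exponential factor, which is harmless for zeros. In return it asks only that the spectrum have small \emph{measure}. The set of points that avoid an $\eps$-ball for a time of order $\log N$ has small measure once $\eps^{2m}\log N$ is somewhat large, and this is the source of the exponent $\frac1{2m}$.

We do not know whether the factor $(\log\log N)^2$ in \eqref{scale} is needed. Nor do we claim that Theorem \ref{thm:zeros} is optimal for $m\ge2$ or in the smooth case.

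\subsection{Maps satisfying the hypotheses}

\begin{prop}\label{prop:examples}
Conditions \textup{(D)} and \textup{(H)} hold for
\begin{itemize}
\item[(a)] every $C^\infty$ area-preserving Anosov diffeomorphism of $\R^2/\Z^2$;
\item[(b)] every $A\in\Sp(2m,\Z)$ whose characteristic polynomial is irreducible over $\mathbb Q$ and has one root of strictly larger modulus than all the others.
\end{itemize}
\end{prop}

For $m\ge2$ the Anosov property alone is not enough, as an example of Kelmer's type \cite{Ke} shows. If $B\in\operatorname{GL}(m,\Z)$ is hyperbolic, the Dirac comb on $\Z^m$ is an eigenvector for $\operatorname{diag}(B,(B^{\mathsf T})^{-1})$. The associated section is exponentially small away from a Lagrangian subtorus, and its zeros do not equidistribute.

\section{Background}

The letters $c,C$ denote positive constants depending only on $\chi$ and its quantization. They may change from line to line.

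\subsection{Sections and Gaussian states}
We refer to \cite{Fo,NV,Z} for this material. Write $z=(x,\xi)\in\R^m\times\R^m$ and $\omega(z,z')=\xi\cdot x'-x\cdot\xi'$, and use the complex coordinate $x-i\xi$. Put
\[
\hbar=(2\pi N)^{-1},\qquad\delta=\sqrt\hbar .
\]
The Weyl translations $T_z=\exp\frac i\hbar(\xi\cdot\hat x-x\cdot\hat\xi)$ on $L^2(\R^m)$ satisfy $T_zT_w=e^{i\omega(z,w)/2\hbar}T_{z+w}$. For $S\in\Sp(2m,\R)$ we have $\|S^{-1}\|=\|S\|\ge1$, and the metaplectic operator $\hat S$ satisfies $\hat ST_z=T_{Sz}\hat S$. Define
\[
\varphi=(\pi\hbar)^{-m/4}e^{-|x|^2/2\hbar},\qquad\varphi_{S,z}=T_z\hat S\varphi,\qquad\varphi_z=\varphi_{I,z}.
\]
For each $S$ these states resolve the identity, and their overlaps are Gaussian:
\begin{gather}
\psi=(2\pi\hbar)^{-m}\int_{\R^{2m}}\ip\psi{\varphi_{S,z}}\varphi_{S,z}\,dz,\label{resol}\\
|\ip{\varphi_{S,z}}{\varphi_{S',z+w}}|\le\exp\Big(-\frac1{2\hbar}\,w\cdot(SS^{\mathsf T}+S'S'^{\mathsf T})^{-1}w\Big).\label{overlap}
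\end{gather}

Let $\hcal_N$ be the $N^m$-dimensional space of tempered distributions $\psi$ with $T_k\psi=(-1)^{Nk_1\cdot k_2}\psi$ for all $k=(k_1,k_2)\in\Z^{2m}$. The Bargmann transform $\psi\mapsto\ip\psi{\varphi_z}$ identifies $\hcal_N$ with $H^0(M,L^N)$, and $\|s(z)\|_{h^N}=|\ip\psi{\varphi_z}|$. The function $\log\|s\|^2_{h^N}+\pi N|z-p|^2$ is plurisubharmonic for each $p$. Consequently
\begin{equation}\label{submean}
\|s(z)\|_{h^N}^2\le CN^m\int_{B(z,\delta)}\|s\|_{h^N}^2\,dV.
\end{equation}
We shall work with the periodic functions
\[
H_S[\psi](z)=|\ip\psi{\varphi_{S,z}}|,\qquad\text{and put}\quad\|\psi\|_\infty=\sup H_I[\psi].
\]

\begin{lem}\label{lem:frames}
We have $H_S[\psi]\le C\|S\|^{2m}\|\psi\|_\infty$. If $\kappa=\|S'^{-1}S\|$ and $\tau\ge1$, then
\[
H_S[\psi](y)\le C\kappa^{2m}\Big(\sup_{|S'^{-1}(y'-y)|\le C\kappa\delta\sqrt\tau}H_{S'}[\psi](y')+\|S'\|^{2m}e^{-\tau}\|\psi\|_\infty\Big).
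\]
\end{lem}

\begin{proof}
Expand $\varphi_{S,y}$ by \eqref{resol} in the states $\varphi_{S',y+\delta S'v}$. By \eqref{overlap} the coefficients are at most $e^{-|v|^2/4\kappa^2}$. Taking $S'=I$ gives the first claim. Splitting the integral at $|v|=C\kappa\sqrt\tau$ gives the second.
\end{proof}

\subsection{Quantization}\label{sec:quant}
Lift $\chi$ to $\R^{2m}$. Let $\alpha=\frac12\omega(z,dz)$, and choose $\Gamma$ with $d\Gamma=\chi^*\alpha-\alpha$. The connection-preserving lift of $\chi$ acts on functions by $(PF)(\chi z)=e^{i\Gamma(z)/\hbar}F(z)$. The map is \emph{quantizable} if $P$ preserves the sections of $L^N$, and $N$ always ranges over integers for which this is so.

Let $\sigma_N$ be functions on $M$ converging in $C^\infty$ to a nowhere vanishing function $\sigma$; for instance $\sigma_N=1$. In the \emph{analytic case} we assume that $\chi$ is real-analytic and that the $\sigma_N$ are holomorphic and uniformly convergent in a fixed complex strip. With $\Pi_N$ the Szeg\H o projector, put $V=\Pi_NP\sigma_N\Pi_N$. On the side of distributions,
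\begin{equation}\label{V}
V\psi=(2\pi\hbar)^{-m}\int_{\R^{2m}}\sigma_N(w)e^{i\Gamma(w)/\hbar}\ip\psi{\varphi_w}\,\varphi_{\chi w}\,dw,
\end{equation}
a formula that also defines $V$ on $L^2(\R^m)$. For large $N$, $V$ is invertible on $\hcal_N$ (Lemma \ref{lem:sqrt}), and we set
\[
U=U_N=(VV^*)^{-1/2}V .
\]
If $\sigma_N$ is chosen to make $V$ unitary, as in \cite{CZ}, then $U=V$. The adjoint $V^*$ is an operator of the same type for $\chi^{-1}$, and its unitary part is $U^{-1}$. All our statements are therefore symmetric under time reversal.

The composition law of the $T_z$ shows that $T_{-\chi y}VT_y$ equals, up to a constant phase, the operator \eqref{V} built from the amplitude $\sigma_N(y+\cdot)$ and from
\begin{equation}\label{cov}
\chi_y(w)=\chi(y+w)-\chi(y),\qquad\Gamma_y(w)=\frac12\int_0^1\omega\big(\chi_y(tw),D\chi(y+tw)w\big)\,dt .
\end{equation}
Note that $\Gamma_y(w)=O(|w|^3)$ near $0$. If $\chi=A$ is linear and $\sigma_N=1$, then $VT_y=T_{Ay}V$, so $V=c_A\hat A$ by Schur's lemma. Here $|c_A|\le1$, and $c_A\neq0$ because $\ip{V\varphi}\varphi>0$. So for cat maps $U$ is the metaplectic quantization.

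\subsection{Consequences of domination}\label{sec:dyn}
Let $e^\Lambda=\sup\|D\chi^{\pm1}\|$. Since $\omega$ is invariant, $\|D\chi^{\pm t}|_{E^\mp_y}\|\asymp1/J^\pm_t(y)$. Hence
\begin{equation}\label{norm}
\|D\chi^{\pm t}(y)\|\le CJ_t^\pm(y)\qquad(t\ge0).
\end{equation}
The leaves of $\wcal^\pm$ are uniformly $C^2$ curves \cite{HPS}. Summing a geometric series gives the usual bounded distortion: if $I$ is a leaf segment and $\chi^{\pm t}I$ has bounded length, then $J^\pm_t\asymp|\chi^{\pm t}I|/|I|$ on $I$.

\section{Proof of the general lower bound (Theorem \ref{thm:general})}

The only property of $U$ that we use is the following estimate on the propagation of Gaussian states. Its proof is given in Appendix \ref{app}.

\begin{prop}\label{prop:step}
Let $1\le\tau\le N^{1/100}$ in the analytic case, and $1\le\tau\le B\log N$ in the smooth case, where $B$ is arbitrary. Suppose that $\|S\|\le N^{1/100}$ and $\|S'^{-1}D\chi(y)S\|\le2e^\Lambda$. Then for large $N$ and all $\psi\in\hcal_N$,
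\[
H_S[\psi](y)\le C\|S\|^C\Big(\sup_{|S'^{-1}(y'-\chi y)|\le C\delta\sqrt\tau}H_{S'}[U\psi](y')+e^{-\tau}\|U\psi\|_\infty\Big),
\]
with $C$ independent of $B$. The same holds for $U^{-1}$ and $\chi^{-1}$.
\end{prop}

\subsection{An uncertainty principle}
We use the unitary Fourier transform on $\R$ and write $D=-i\,d/dx$.

\begin{lem}\label{lem:band}
Let $\ell,\rho\ge1$ and $n\ge2$. Let $Y\subset[-\rho,\rho]$ be a union of at most $n/2$ closed intervals, each of length at most $1/(2\ell)$. Let $(x_j)_{j\in\Z}$ divide $\R$ into intervals of length at most $\ell$. Suppose that $f\in\mathcal S(\R)$ and $\mathcal E>0$ satisfy
\begin{equation}\label{bandhyp}
\|Q\hat f\|_{L^2(\R\setminus Y)}\le\mathcal E,\qquad\sum_j|Q(D)f(x_j)|\le\mathcal E
\end{equation}
for every monic polynomial $Q$ of degree at most $n$ with all its zeros in $[-\rho,\rho]$. Then $\|f\|_{L^2}\le5\ell(2\ell)^n\mathcal E$.
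\end{lem}

\begin{proof}
Call such polynomials admissible. Let $d\mu=1_Y|\hat f|^2d\xi$, and let $\|\cdot\|_\mu$ be the norm of $L^2(\mu)$. Since $\|f\|_{L^2}\le\|1\|_\mu+\mathcal E$, it suffices to derive a contradiction from $\|1\|_\mu>4\ell(2\ell)^n\mathcal E$.

For $g\in\mathcal S(\R)$ and real $\xi_0$, integrating the derivative of $e^{-i\xi_0x}g$ from $x_j$ on each interval gives
\[
\|g\|_{L^2}\le\ell\,\|(D-\xi_0)g\|_{L^2}+\sqrt\ell\,\sum_j|g(x_j)|.
\]
Take $g=Q(D)f$, with $Q$ admissible of degree less than $n$, and $|\xi_0|\le\rho$. By \eqref{bandhyp},
\[
\|Q\|_\mu\le\ell\,\|(\xi-\xi_0)Q\|_\mu+2\ell\mathcal E.
\]
So whenever $\|Q\|_\mu\ge4\ell\mathcal E$ we have
\begin{equation}\label{lower}
\|(\xi-\xi_0)Q\|_\mu\ge\frac1{2\ell}\|Q\|_\mu .
\end{equation}
By induction on the degree, every admissible $Q$ satisfies $\|Q\|_\mu\ge(2\ell)^{-\deg Q}\|1\|_\mu\ge4\ell\mathcal E$. Thus \eqref{lower} holds for all admissible $Q$ of degree less than $n$.

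Let $P_n$ be the monic orthogonal polynomial of degree $n$ for $\mu$. It has $n$ simple zeros in the convex hull of $Y$ \cite[Theorem 3.3.1]{Sz}. The intervals of $Y$ and the gaps between them are fewer than $n$ in number, so two zeros $\xi_0\pm r$ lie in the same interval or in the same gap. The polynomial $Q=P_n/((\xi-\xi_0)^2-r^2)$ is admissible of degree $n-2$, and
\[
0=\int P_nQ\,d\mu=\int\big((\xi-\xi_0)^2-r^2\big)Q^2\,d\mu .
\]
If the two zeros were in a gap, the integrand would be positive $\mu$-almost everywhere. So they are in an interval of $Y$, and $r\le1/(4\ell)$. But the identity says that $\|(\xi-\xi_0)Q\|_\mu=r\|Q\|_\mu$, contradicting \eqref{lower}.
\end{proof}

\subsection{Escaping points}
Fix $p$, $\eps$ and $\tau$ as in Theorem \ref{thm:general}.

\begin{defin}
A point $y$ is \emph{$b$-escaping for $\chi^{\pm1}$ at time $t\ge0$} if $\chi^{\pm t}y\in B(p,\eps/2)$ and $J^\pm_t(y)\le\eps/b$.
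\end{defin}

Such a point is also $b'$-escaping for $b'\le b$. If $b\ge\delta$, then $t\le C\log N$.

\begin{lem}\label{lem:holes}
There is an integer $K\ge2$ with $\log K\le C\Theta$ and with the following property. Cut a segment $I$ of a leaf of $\wcal^\pm$, with $|I|\le1$, into $K$ equal parts. Then at least $c\,\mm_\eps K$ of the parts consist of points that are $(|I|/K)$-escaping for $\chi^{\pm1}$, at a time $t\ge\Lambda^{-1}\log(1/|I|)$.
\end{lem}

\begin{proof}
Let $t_0$ be the first time at which $|\chi^{\pm t_0}I|\ge1$. Then $t_0\ge\Lambda^{-1}\log(1/|I|)$, and $J^\pm_{t_0}\asymp1/|I|$ on $I$. Put $t=t_0+t_\eps$. By \eqref{hit}, the points of $I$ that $\chi^{\pm t}$ sends into $B(p,\eps/4)$ form a set of length at least $c\,\mm_\eps|I|$. This set meets at least $c\,\mm_\eps K$ parts.

On $I$ we have $J^\pm_t\le Ce^{\Lambda t_\eps}/|I|$, which is at most $\eps K/(4|I|)$ if $K=\lceil4Ce^{\Lambda t_\eps}/\eps\rceil$. The image of each part then has length at most $\eps/4$. So the parts just counted are mapped into $B(p,\eps/2)$.
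\end{proof}

Since $\mm_\eps\le1$, condition \eqref{cond} gives $\Theta^2\le\log\tau$, and therefore $K=\tau^{o(1)}$.

\subsection{Propagation of smallness}
We prove Theorem \ref{thm:general} by contradiction. Let $\psi$ correspond to a section with $\|s\|_{L^2}=1$, so that $1\le\|U^t\psi\|_\infty\le CN^{m/2}$ for all $t$. Assume that
\begin{equation}\label{contra}
H_I[U^t\psi]\le e^{-\tau}\quad\text{on }B(p,\eps)\quad\text{for all }|t|\le C_1\log N .
\end{equation}
We take $C_2$ so large that the factors $N^C$ below are at most $e^{\tau/100}$. We take $a_1$ so small that the factors $\tau^C$ below are at most $N^{1/100}$. The constant $C_1$ is chosen to exceed all the times that occur.

\begin{lem}\label{lem:round}
There is a constant $C_4$ with the following property. If $y$ is $b$-escaping for $\chi$ or for $\chi^{-1}$, with $b\ge C_4\delta\sqrt\tau$, then
\[
H_I[U^{t'}\psi]\le e^{-3\tau/4}\quad\text{on }B(y,b/C_4)\quad\text{for all }|t'|\le\log N.
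\]
\end{lem}

\begin{proof}
Suppose that $y$ escapes for $\chi$ at time $t\le C\log N$. Put $r=b/C_4\ge\delta\sqrt\tau$, and let $|y_0-y|\le r$. Applying Proposition \ref{prop:step} $t$ times with $S=S'=I$, we get
\[
H_I[U^{t'}\psi](y_0)\le C^t\big(\sup H_I[U^{t'+t}\psi](y_t)+N^me^{-\tau}\big),
\]
where the supremum is over sequences with $|y_{j+1}-\chi y_j|\le Cr$. Since $C^t\le N^C$, it is enough by \eqref{contra} to show that $y_t\in B(p,\eps)$.

Put $e_j=y_j-\chi^jy$ and $J_j=J_j^+(y)$. Then $e_{j+1}=D\chi(\chi^jy)e_j+O(|e_j|^2+r)$. By \eqref{norm}, $\|D\chi^{k-j}(\chi^jy)\|\le CJ_k/J_j$, and $\sum_jJ_j^{-1}\le C$. Therefore
\[
\frac{|e_k|}{J_k}\le Cr+C\sum_{j<k}J_j\Big(\frac{|e_j|}{J_j}\Big)^2 .
\]
We also have $\sum_{j\le t}J_j\le CJ_t\le C\eps/(C_4r)$. If $C_4$ is large, induction on $k$ gives $|e_k|\le2CrJ_k$ for $k\le t$. Hence $|e_t|\le2C\eps/C_4\le\eps/2$.
\end{proof}

This lemma sees only holes of width at least $\delta\sqrt\tau$. On the stable side we need much thinner holes, and we detect them with a squeezed state. Let $z_*$ be a point where $H_I[\psi]$ is maximal. Choose $G\in\Sp(2m,\R)$, with $\|G\|\le C$, that sends $\partial_{x_1}$ to a vector $e_+\in E^+_{z_*}$, sends $\partial_{\xi_1}$ to a vector $e_-\in E^-_{z_*}$, and sends the other coordinate directions into $E^0_{z_*}$. Let $\gamma_\pm$ be the leaves of $\wcal^\pm$ through $z_*$, parametrized at constant speed with $\gamma_\pm(0)=z_*$ and $\gamma_\pm'(0)=e_\pm$. Then
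\begin{equation}\label{straight}
|\gamma_\pm(\delta u)-z_*-\delta ue_\pm|\le C\delta^2u^2\le\delta\qquad\text{for }|u|\le\tau^C .
\end{equation}
Let $\Delta_r$ be the symplectic map that multiplies $x_1$ by $r$ and $\xi_1$ by $1/r$. Put
\[
T=\Big\lceil\frac{\log\tau}{2\lambda}\Big\rceil,\qquad R=J_T^-(z_*),\qquad S_0=G\Delta_R,\qquad\rho=2\sqrt\tau,\qquad b_-=\delta(\log\tau)^2 .
\]
Thus $c\sqrt\tau\le R\le\tau^C$.

\begin{lem}\label{lem:squeezed}
Let $|\xi|\le\rho$, and suppose that $y=\gamma_-(\delta\xi)$ is $b_-$-escaping for $\chi^{-1}$ at a time $t\ge T$. If $|y'-y|\le C\delta$, then $H_{S_0}[\psi](y')\le e^{-\tau/2}$.
\end{lem}

\begin{proof}
For $0\le j\le T$ put $S_j=D\chi^{-j}(z_*)S_0$ and $y_j=\chi^{-j}y'$. Then $\|S_j\|\le\tau^C$ and $|y_j-\chi^{-j}z_*|\le\delta\tau^C$. For $w$ within $\delta\tau^C$ of $y_j$, Taylor's formula gives
\begin{gather*}
S_{j+1}^{-1}D\chi^{-1}(w)S_j=I+O(\delta\tau^C),\\
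S_{j+1}^{-1}(\chi^{-1}w-y_{j+1})=S_j^{-1}(w-y_j)+O(\delta^2\tau^C).
\end{gather*}
We may therefore apply Proposition \ref{prop:step} to $U^{-1}$ with $(S,S')=(S_j,S_{j+1})$. Each step costs a factor $\tau^C$ and adds $C\delta\sqrt\tau$ to the radius, measured by $S_{j+1}^{-1}$. After $T$ steps we pass from $S_T$ to $I$ by Lemma \ref{lem:frames}. This gives
\begin{equation}\label{Tsteps}
H_{S_0}[\psi](y')\le e^{C(\log\tau)^2}\Big(\sup_{|w-y_T|\le CT\delta\sqrt\tau\|S_T\|}H_I[U^{-T}\psi](w)+N^me^{-\tau}\Big).
\end{equation}

The map $D\chi^{-T}(z_*)$ stretches $e_-$ by $R$ and contracts $e_+$ by a factor comparable to $R$. So $S_T$ is bounded on the $(x_1,\xi_1)$-plane. On the other coordinates, (D) bounds it by $Ce^{-\lambda T}R$. Hence $\|S_T\|\le CR/\sqrt\tau$.

Near $z_*$ we have $\|D\chi^{-T}\|\le CR$, so $|y_T-\chi^{-T}y|\le CR\delta$. The ball in \eqref{Tsteps} is thus contained in $B(\chi^{-T}y,CTR\delta)$. The point $\chi^{-T}y$ is $b$-escaping at time $t-T$, with $b=b_-J_T^-(y)\ge cR\delta(\log\tau)^2$. For large $N$ we have both $b\ge C_4\delta\sqrt\tau$ and $b/C_4\ge CTR\delta$. By Lemma \ref{lem:round}, the supremum in \eqref{Tsteps} is at most $e^{-3\tau/4}$.
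\end{proof}

\subsection{Completion of the proof}

\subsubsection*{A function of one variable}
Put $\theta=R^2/(1+R^2)\in[\frac12,1)$ and $S_*=G\Delta_{\sqrt\theta}$, so that $\|S_*\|\le C$. Apply Lemma \ref{lem:frames} at $z_*$ with $S=I$ and $S'=S_*$, and with a large constant in place of $\tau$. We obtain a point $z_0$ with
\begin{equation}\label{z0}
|z_0-z_*|\le C\delta,\qquad H_{S_*}[\psi](z_0)\ge c\|\psi\|_\infty\ge c .
\end{equation}
Define $\psi_1\in\mathcal S'(\R)$ by $\ip{\psi_1}g=\ip\psi{T_{z_0}\hat G(g_\delta\otimes\varphi')}$. Here $g_\delta(x_1)=\delta^{-1/2}g(x_1/\delta)$, and $\varphi'$ is the standard Gaussian in the remaining variables. For $g(u)=e^{-(u-x)^2/2r^2+i\xi u}$ this gives
\[
|\ip{\psi_1}g|=(\pi r^2)^{1/4}H_{G\Delta_r}[\psi](z_0+\delta xe_++\delta\xi e_-).
\]
Now let
\[
f(x)=\int\psi_1(u)\,e^{-u^2/2R^2}\,e^{-(x-u)^2/2}\,du .
\]
This function is Schwartz and extends to an entire function. Taking its Fourier transform, and completing the square in $u$, we find
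\begin{align}
|\hat f(\xi)|&=(\pi R^2)^{1/4}e^{-\xi^2/2}\,H_{S_0}[\psi](z_0+\delta\xi e_-),\label{fhat}\\
|f(x+i\eta)|&=(\pi\theta)^{1/4}\exp\Big(\frac{\eta^2}2-\frac{x^2}{2+2R^2}\Big)H_{S_*}[\psi](z_0+\delta\theta xe_+-\delta\eta e_-).\label{fx}
\end{align}
In particular $|f(0)|\ge c$. We shall apply Lemma \ref{lem:band} to $f$ with
\[
n=\lfloor\tau/(\log\tau)^2\rfloor,\qquad\ell=C_5K\sqrt\tau,\qquad\mathcal E=e^{-\tau/3},
\]
where $C_5$ is a large constant. Note that $(2\ell)^n$ and $(\rho+n)^n$ are at most $\tau^n=e^{o(\tau)}$.

\subsubsection*{The points $x_j$}
Cut $\R$ into intervals of length $\ell/3$. The map $x\mapsto\gamma_+(\delta\theta x)$ sends each of them to a leaf segment of length at least $cC_5K\delta\sqrt\tau$. By Lemma \ref{lem:holes}, we can choose a point $x_j$ in every second interval so that $\gamma_+(\delta\theta x_j)$ is $(cC_5\delta\sqrt\tau)$-escaping for $\chi$. The gaps between these points lie between $\ell/3$ and $\ell$.

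Suppose that $|x_j|\le R\tau$ and $|x+i\eta-x_j|\le1$. By \eqref{straight} and \eqref{z0}, the argument of $H_{S_*}[\psi]$ in \eqref{fx} is within $C\delta$ of $\gamma_+(\delta\theta x_j)$. If $C_5$ is large, Lemmas \ref{lem:round} and \ref{lem:frames} give $|f(x+i\eta)|\le e^{-\tau/2}$. For $|x_j|>R\tau$, the Gaussian factor in \eqref{fx} gives instead the bound $N^me^{-cx_j^2/R^2}$, and these bounds sum to less than $e^{-\tau}$.

For admissible $Q$, Cauchy's inequalities give
\[
|Q(D)f(x_j)|\le(\rho+n)^n\sup_{|\zeta-x_j|\le1}|f(\zeta)|.
\]
At most $\tau^C$ of the points satisfy $|x_j|\le R\tau$. The second condition in \eqref{bandhyp} follows.

\subsubsection*{The set $Y$}
Identify $[-\rho,\rho]$ with a segment of $\gamma_-$ by $\xi\mapsto\gamma_-(\delta\xi)$. Cut the segment into $K$ equal parts, discard the escaping parts supplied by Lemma \ref{lem:holes}, and repeat on each remaining part. Continue for as long as the new parts have length at least $b_-$. Since $\delta\rho/b_-=\tau^{1/2-o(1)}$ and $K=\tau^{o(1)}$, the number of rounds is at least $\log\tau/(3\log K)$.

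Let $Y\subset[-\rho,\rho]$ correspond to the union of the closed parts that remain. By \eqref{cond}, if $C_3$ is large,
\[
|Y|\le2\rho\exp\Big(-\frac{c\,\mm_\eps\log\tau}\Theta\Big)\le\frac{2\rho}{(K\log\tau)^3}.
\]
Each remaining part corresponds to an interval of length at least $1$. So $Y$ is a union of at most $3\ell|Y|\le C\tau/(\log\tau)^3\le n/2$ closed intervals of length at most $1/(2\ell)$.

If $\xi\in[-\rho,\rho]\setminus Y$, then $\gamma_-(\delta\xi)$ is $b_-$-escaping for $\chi^{-1}$. Its escape time is at least $\Lambda^{-1}\log(1/(C\delta\rho))$, which exceeds $T$ if $a_1$ is small. By \eqref{straight}, \eqref{z0}, \eqref{fhat} and Lemma \ref{lem:squeezed}, we get $|Q\hat f(\xi)|\le(2\rho)^n\tau^Ce^{-\tau/2}$ for admissible $Q$. For $|\xi|>\rho=2\sqrt\tau$ we have $|Q(\xi)|\le(2|\xi|)^n\le e^{\xi^2/8}$, so \eqref{fhat} gives $|Q\hat f(\xi)|\le N^Ce^{-3\xi^2/8}$. The first condition in \eqref{bandhyp} follows.

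\subsubsection*{The contradiction}
Lemma \ref{lem:band} now gives $\|f\|_{L^2}\le e^{-\tau/3+o(\tau)}$. Using \eqref{fhat} again for $|\xi|>\rho$, we conclude that
\[
c\le|f(0)|\le\int|\hat f|\,d\xi\le\sqrt{2\rho}\,\|f\|_{L^2}+e^{-\tau}.
\]
This is false for large $N$, and Theorem \ref{thm:general} is proved.\qed

\section{Proofs of the results on masses and zeros}

\subsection{Proof of Theorem \ref{thm:mass}}
Take $\eps=\eps_N/2$. In the analytic case let $\tau=N^{a'}$ with $a'=\min(a/2,a_1)$. By (H), the right side of \eqref{cond} is at most $C(\log\log N)^2$, with $C$ independent of $C_0$. The left side is at least $c\,a'C_0^{2m}(\log\log N)^2$. So \eqref{cond} holds if $C_0$ is large. In the smooth case let $\tau=C_2\log N$. The same computation applies, with $\log\log\log N$ in place of $\log\log N$. By Theorem \ref{thm:general} and \eqref{submean}, the maximum in Theorem \ref{thm:mass} is at least $cN^{-m}e^{-2\tau}$.\qed

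\subsection{Proof of Theorem \ref{thm:zeros}}
Let $s$ be an eigensection with $\|s\|_{L^2}=1$. Put $u=\log\|s\|^2_{h^N}$ and $\eps=\eps_N$. By \eqref{submean}, $u\le C\log N$. By Theorem \ref{thm:mass} with $a=\frac12$, every ball $B(p,\eps)$ contains a point $p'$ with $u(p')\ge-\sqrt N$.

Since $u+\pi N|z-p'|^2$ is plurisubharmonic, the mean of $u$ over $B(p',2\eps)$ is at least $-\sqrt N-4\pi N\eps^2\ge-CN\eps^2$. Together with the upper bound on $u$, this gives $\int_{B(p,\eps)}|u|\,dV\le CN\eps^{2m+2}$. Covering $B(p,r)$ by $C(r/\eps)^{2m}$ such balls, we obtain
\begin{equation}\label{L1}
\int_{B(p,r)}|u|\,dV\le CN\eps^2r^{2m}\qquad(r\ge\eps).
\end{equation}
The Poincar\'e--Lelong formula reads $[Z_s]-N\omega=\frac i{2\pi}\ddbar u$, and $D_{p,r}^*\omega=r^2\omega$. Therefore
\[
\int\eta\wedge\Big(\frac1{Nr^2}D_{p,r}^*[Z_s]-\omega\Big)=\frac1{Nr^2}\int_{B(0,1)}u(p+rz)\,\frac i{2\pi}\ddbar\eta ,
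\]
and \eqref{L1} bounds the right side by $C\|\eta\|_{C^2}\eps^2/r^2$.

Taking $r=\eps$, we see that the positive closed current $(N\eps^2)^{-1}D^*_{p,\eps}[Z_s]$ has bounded mass in $B(0,\frac12)$. Its Lelong number at $0$, which is $\operatorname{ord}_p(s)/(N\eps^2)$, is therefore bounded.\qed

\subsection{Proof of Corollary \ref{cor:dense}}
Fix $\eps$. By compactness, every sufficiently long leaf segment meets every ball of radius $\eps/8$. Hence there are hitting parameters at scale $\eps$, with $t_\eps$ large and $\mm_\eps=c\,\eps e^{-\Lambda t_\eps}$. They do not depend on $N$, so \eqref{cond} holds with $\tau=C_2\log N$ for large $N$. The proof of \eqref{L1} then gives $\limsup\frac1N\|u\|_{L^1(M)}\le C\eps^2$. Let $\eps\to0$ and apply the Poincar\'e--Lelong formula.\qed

\section{Proofs of optimality and of the examples}

\subsection{Proof of Theorem \ref{thm:sharp}}
By the Cayley--Hamilton theorem, $A^j-A^{-j}=u_j(A-A^{-1})$ for integers $u_j$ that grow exponentially. Put $N=|u_j|$, so that $j\le C\log N$ and $A^{2j}\equiv I\bmod N$. It follows that $A^{12j}\equiv I\bmod2N$: for even $N$ one squares, and for odd $N$ one uses $A^6\equiv I\bmod 2$.

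Consequently $U^{12j}$ commutes on $\hcal_N$ with all $T_{k/N}$, $k\in\Z^2$. These operators act irreducibly, so $U^{12j}$ is a scalar. Some eigenspace therefore has dimension $d\ge N/(12j)$, and it contains a nonzero section vanishing at $p$ to order at least $d-1$.

For this section, the positive measure $\frac1{Nr^2}D^*_{p,r}[Z_s]$ has an atom of mass at least $c/(r^2\log N)$ at the origin. If $r^2\log N$ stays bounded, these measures cannot converge to $\omega$.\qed

\subsection{Proof of Proposition \ref{prop:sharp}}
Requiring $U^ts$ to vanish to order $k$ at $p$ for all $|t|\le C\log N$ imposes at most $(2C\log N+1)k^m$ linear conditions. This number is less than $N^m$ for $k=\lfloor c'N(\log N)^{-1/m}\rfloor$ with $c'$ small, so there is a normalized solution $s$. Put $r=\sqrt{k/N}$. The Schwarz lemma on $B(p,r)$ and \eqref{submean} give
\[
\|U^ts(z)\|_{h^N}\le C'N^{m/2}e^{\pi k/2}\big(|z-p|/r\big)^k .
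\]
For $|z-p|\le e^{-3}r$ and large $N$, this is at most $e^{-k}$.\qed

\subsection{Proof of Proposition \ref{prop:examples}}
(a) Condition (D) holds with $E^\pm$ the unstable and stable directions and $E^0=0$. For (H) we use Margulis's thickening argument, together with two standard facts. The stable foliation is $C^1$ \cite[Chapter 19]{KH}, and correlations of Lipschitz functions decay exponentially \cite{Bo}:
\[
\Big|\int g_1\,(g_2\circ\chi^t)-\int g_1\int g_2\Big|\le Ce^{-ct}\|g_1\|_{\rm Lip}\|g_2\|_{\rm Lip}.
\]
Let $W$ be an unstable segment of length one. Thicken a subsegment of fixed small length by stable segments of length $c\eps$. The resulting set $\mathcal R$ is a bi-Lipschitz image of a rectangle. Choose $0\le g_1,g_2\le1$, supported in $\mathcal R$ and $B(p,\eps/8)$ respectively, with Lipschitz norms $O(1/\eps)$ and with $\int g_1\ge c\eps$, $\int g_2\ge c\eps^2$.

For $t=\lceil C\log\frac1\eps\rceil$, it follows that $\mathcal R\cap\chi^{-t}B(p,\eps/8)$ has area at least $c\eps^3$. The stable segments stay shorter than $\eps/8$ under iteration. So this set lies in the thickening of $W'=W\cap\chi^{-t}B(p,\eps/4)$, which has area at most $C\eps|W'|$. Thus $|W'|\ge c\eps^2$. Stable segments are treated in the same way.

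(b) The dominant root $\mu$ is real and simple. Let $E^\pm$ be the eigenlines of $\mu^{\pm1}$. Eigenvectors are $\omega$-orthogonal unless their eigenvalues are reciprocal, so $E^0$ is the sum of the other eigenspaces, and (D) holds.

Let $v$ span $E^\pm$ and have algebraic integer entries in $\mathbb Q(\mu)$. By irreducibility, the Galois conjugates of $v$ span $\mathbb C^{2m}$. So for $k\in\Z^{2m}\setminus\{0\}$ the norm of $k\cdot v$ is a nonzero integer, and $|k\cdot v|\ge c|k|^{1-2m}$.

Let $0\le g\le1$ be a fixed bump function rescaled to $B(p,\eps/4)$. Expanding $g$ in a Fourier series, we see that its mean over a segment of length $l$ parallel to $v$ differs from $\int g\ge c\eps^{2m}$ by at most
\[
\frac Cl\sum_k|\hat g(k)|\,|k|^{2m-1}\le \frac Cl\,\eps^{1-2m}.
\]
Since $A^{\pm t}$ stretches leaves uniformly by $|\mu|^t$, \eqref{hit} holds with $\mm_\eps=c\eps^{2m}$ as soon as $|\mu|^{t_\eps}\ge C\eps^{-4m}$.\qed

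\appendix
\section{Propagation of Gaussian states}\label{app}

We prove Proposition \ref{prop:step}. Propagation of Gaussian states along the linearized dynamics is classical \cite{CR}. We need exponentially small tails, which we obtain by contour deformation, as in \cite{Sj}. Put $\nu=N^{1/100}$. We call a quantity \emph{negligible} if it is $O(e^{-c\nu^2})$ in the analytic case, and $O(N^{-\infty})$ in the smooth case. For large $N$, a negligible quantity times $N^C$ is at most $e^{-\tau}$.

\subsection{The unitarizing factor}

\begin{lem}\label{lem:sqrt}
For large $N$, $V$ is invertible on $\hcal_N$, and
\[
(VV^*)^{-1/2}=\sum_{k\in\Z^{2m}}\beta(k)T_{k/N},
\]
where $\sum|\beta(k)|\le C$ and $\sum_{|k|>\nu^{10}}|\beta(k)|$ is negligible.
\end{lem}

\begin{proof}
By symmetry we may treat $V^*V$ instead. The Weyl symbol at $0$ of the rank one operator $\ip\cdot{\varphi_w}\varphi_u$ is $2^m\ip{\varphi_{-u}}{\varphi_w}$. Also $\ip{\varphi_w}{\varphi_u}=\exp(-(|w-u|^2+2i\omega(u,w))/4\hbar)$. By \eqref{V} and \eqref{cov}, the Weyl symbol of $V^*V$ is therefore the periodic function
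\[
b_N(z)=2^m(2\pi\hbar)^{-2m}\iint\sigma_N(z+w)\,\overline{\sigma_N(z+u)}\,e^{-\Psi_z(u,w)/\hbar}\,du\,dw,
\]
where
\begin{align*}
\Psi_z(u,w)={}&\tfrac14|\chi_zu-\chi_zw|^2+\tfrac14|u+w|^2\\
&+\tfrac i2\omega(\chi_zu,\chi_zw)+\tfrac i2\omega(u,w)+i\Gamma_z(u)-i\Gamma_z(w).
\end{align*}
Since $\chi$ is bi-Lipschitz, $\re\Psi_z\ge c(|u|^2+|w|^2)$. By \eqref{cov}, every $z$-derivative of $\Psi_z$ is $O(|u|^2+|w|^2)$. Hence $b_N$ is bounded in $C^\infty$. In the analytic case, the lower bound on $\re\Psi_z$ persists for $z$ in a thin complex strip, and $b_N$ is holomorphic and uniformly bounded there.

Rescale $u,w$ by $\delta$ and use dominated convergence. Then $b_N(z)$ tends to the corresponding integral for the linear map $D\chi(z)$, namely
\[
b_\infty(z)=|\sigma(z)|^2\,|c_{D\chi(z)}|^2>0.
\]

The Weyl quantization of $e^{2\pi i\omega(k,z)}$ is $T_{k/N}$. These operators preserve $\hcal_N$, and $T_{k/N}T_{l/N}=e^{i\pi\omega(k,l)/N}T_{(k+l)/N}$. Consider the Banach algebra of Fourier series with this twisted product $\#$ and with norm $\sum_k|\hat a(k)|\varpi(k)$. Here $\varpi(k)=e^{c|k|}$ with $c$ small in the analytic case, and $\varpi(k)$ is any power of $1+|k|$ in the smooth case. In this norm $b_N\to b_\infty$, and $\#$ tends to the pointwise product, uniformly on compact sets of symbols.

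Let $\zeta$ range over a compact set disjoint from the range of $b_\infty$. The left and right $\#$-products of $b_N-\zeta$ with $(b_\infty-\zeta)^{-1}$ tend to $1$ uniformly. So $b_N-\zeta$ has a uniformly bounded $\#$-inverse. In particular, the spectrum of $V^*V$ on $\hcal_N$ lies inside a fixed contour in the right half-plane. Integrating $\zeta^{-1/2}$ against the resolvent over this contour gives $\sum|\beta(k)|\varpi(k)\le C_\varpi$.
\end{proof}

\subsection{Matrix elements of $V$}

\begin{lem}\label{lem:matrix}
Let $\|S\|\le\nu$, $A=D\chi(y)$ and $S'=AS$. Put $\kcal(v)=\ip{V\varphi_{S,y}}{\varphi_{S',\chi y+\delta S'v}}$. Then
\[
|\kcal(v)|\le C\|S\|^{2m}e^{-|v|^2/4}+\mathcal R(v),
\]
where $\int_{\R^{2m}}\mathcal R(v)\,dv$ is negligible.
\end{lem}

\begin{proof}
Translate by \eqref{cov}, and rescale phase space by $\delta$ so that $\hbar=1$. The map and its phase become
\[
\tilde\chi(w)=\delta^{-1}\chi_y(\delta w)=Aw+O(\delta|w|^2),\qquad\tilde\Gamma(w)=\delta^{-2}\Gamma_y(\delta w)=O(\delta|w|^3).
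\]
With $z'=S'v$ we have, up to a phase,
\begin{equation}\label{K}
\kcal(v)=(2\pi)^{-m}\int\sigma_N(y+\delta w)\,e^{i\tilde\Gamma(w)}\ip{\varphi_{S,0}}{\varphi_w}\ip{\varphi_{\tilde\chi w}}{\varphi_{S',z'}}\,dw .
\end{equation}
By \eqref{overlap}, the integrand is at most $C\exp(-c(|w|^2+|\tilde\chi w-z'|^2)/\nu^2)$. Since $|v|\le C\nu|z'|\le C\nu(|w|+|\tilde\chi w-z'|)$, we get $|\kcal(v)|\le C\nu^{2m}e^{-c|v|^2/\nu^4}$. The integral of this bound over $|v|>\nu^4$ is negligible.

Now let $|v|\le\nu^4$, so that $|z'|\le C\nu^5$, and put $\varrho=\nu^{10}$. The part $|w|\ge2\varrho$ of \eqref{K} is negligible. We have $\ip{\varphi_{S,0}}{\varphi_w}=\kappa_Se^{-q_S(w)}$, where $|\kappa_S|\le1$ and $q_S$ is a complex quadratic form. Its coefficients are bounded independently of $S$ \cite[Chapter 4]{Fo}, and $\re q_S(w)\ge|w|^2/(4\|S\|^2)$ for real $w$. So \eqref{K} can be written as $\kappa\int g\,e^{-\Phi}dw$, where $|\kappa|\le1$ and
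\[
\Phi(w)=q_S(w)+\bar q_{S'}(Aw-z')+\tfrac i2\omega(z',Aw).
\]
Here $\bar q_{S'}$ has the conjugate coefficients, and the factor $g$ collects the amplitude and all the nonlinear terms. Replacing $g$ by $1$ gives the matrix element of $c_A\hat A$. By \eqref{overlap}, therefore,
\begin{equation}\label{lin}
\Big|\kappa\int e^{-\Phi}\,dw\Big|\le e^{-|v|^2/4}.
\end{equation}

In the analytic case, $g$ is holomorphic on the complex ball $|w|\le3\varrho$. There it equals $\sigma_N(y+\delta w)\exp O(\delta\varrho^3)$, and it is bounded because $\delta\varrho^3\to0$. In the smooth case, replace $\tilde\chi$, $\tilde\Gamma$ and the amplitude by their Taylor polynomials of high order on $|w|\le2\varrho$. Since $|e^{-\Phi}|\le1$ for real $w$, this changes the integral by an arbitrarily high power of $1/N$. The new $g$ is holomorphic, and for large $N$ it obeys a bound independent of the order.

The quadratic part $\Phi_2$ of $\Phi$ has bounded coefficients, and $\re\Phi_2(w)\ge|w|^2/(4\|S\|^2)$ for real $w$. Hence $\Phi$ has a unique complex critical point $w_c$, and $|w_c|\le C\nu^2|z'|\le C\nu^7$. Deform the contour to $w+i\vartheta(w/\varrho)\im w_c$, where $0\le\vartheta\le1$ is a cutoff equal to $1$ on the unit ball and supported in the ball of radius $2$.

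On the part $\varrho\le|w|\le2\varrho$ we have $\re\Phi\ge\varrho^2/(4\nu^2)-C\varrho\nu^7\ge c\nu^{18}$, so its contribution is negligible. On the part $|w|\le\varrho$, the phase equals $\Phi(w_c)+\Phi_2(w-\re w_c)$. Its contribution is at most $C\|S\|^{2m}|\kappa e^{-\Phi(w_c)}|$. Finally,
\[
\Big|\int e^{-\Phi}\,dw\Big|=\pi^m|\det\Phi_2|^{-1/2}\,|e^{-\Phi(w_c)}|\ge c\,|e^{-\Phi(w_c)}|,
\]
and \eqref{lin} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}
Suppose first that $S'=D\chi(y)S$. Write $\psi=V^*\psi'$ with $\psi'=(VV^*)^{-1/2}U\psi$. By Lemma \ref{lem:sqrt}, $\|\psi'\|_\infty\le C\|U\psi\|_\infty$. Expanding $V\varphi_{S,y}$ by \eqref{resol}, we get
\[
H_S[\psi](y)=|\ip{\psi'}{V\varphi_{S,y}}|\le(2\pi)^{-m}\int|\kcal(v)|\,H_{S'}[\psi'](\chi y+\delta S'v)\,dv .
\]
By Lemmas \ref{lem:matrix} and \ref{lem:frames}, the region $|v|>C\sqrt\tau$ contributes at most $C\|S\|^Ce^{-\tau}\|U\psi\|_\infty$. The remaining region contributes at most $C\|S\|^{2m}$ times the supremum of $H_{S'}[\psi']$ over it.

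By Lemma \ref{lem:sqrt},
\[
H_{S'}[\psi'](y')\le\sum_k|\beta(k)|\,H_{S'}[U\psi](y'-k/N).
\]
The terms with $|k|>\nu^{10}$ add up to at most $e^{-\tau}\|U\psi\|_\infty$. The other terms have $|S'^{-1}k/N|\le C\nu^{11}/N\le\delta$. This proves the proposition for $S'=D\chi(y)S$. The general case follows from Lemma \ref{lem:frames} with $\kappa\le2e^\Lambda$, and the statement for $U^{-1}$ follows by symmetry.\qed

\end{document}
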